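\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{Lemm}[Theo]{Lemma}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Universality of Hardy spaces of Dirichlet series]{Universality of Hardy spaces of Dirichlet series and the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

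\begin{abstract}
For $1\le p\le\infty$ we prove that every finite dimensional subspace of $L_p$ is almost isometric to an almost contractively complemented subspace of the Hardy space $\Hc_p$ of ordinary Dirichlet series. This determines the space $\Hc_\infty=H_\infty(\T^\infty)$ of bounded Dirichlet series up to isomorphism: it is Johnson's universal conjugate space $C_\infty$. Hence $\Hc_\infty$ contains a complemented copy of the dual of every separable Banach space, and it fails the approximation property. We also identify the dual of $\Hc_1$, which fails this property as well. Finally, we show that a separable Banach space has the bounded approximation property if and only if it is isomorphic to a complemented subspace of the uniform closure of the $\lambda$-Dirichlet polynomials for some frequency $\lambda$.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\lambda=(\lambda_n)$ be a frequency, and let $\Hc_p(\lambda)$, $1\le p\le\infty$, be the associated Hardy spaces of Dirichlet series $\sum a_ne^{-\lambda_ns}$. Defant and Schoolmann show in \cite{DS2} that one classical summation method works in these spaces regardless of $\lambda$. For $p<\infty$ the first Riesz means of any positive order converge in norm. For $p=\infty$ they are uniformly bounded, but norm convergence is only obtained after a translation to the right.

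\medskip

This raises two questions. Can bounded Dirichlet series be approximated in norm by some other linear method, that is, does $\Hc_\infty(\lambda)$ have the approximation property? And apart from what the Riesz means provide, what structure does a Banach space inherit from being a Hardy space of Dirichlet series?

\medskip

We answer the first question in the negative for ordinary Dirichlet series $\sum a_nn^{-s}$, or equivalently for bounded holomorphic functions on the infinite dimensional polydisc. For $\lambda=(n)$ it is the well-known approximation problem for $H_\infty(\D)$, and this case is not settled here.

\medskip

The negative answer comes from a complete isomorphic description of $\Hc_\infty=\Hc_\infty((\log n))$. Up to isomorphism, it is the only dual of a separable Banach space in which all duals of separable Banach spaces are complemented. In particular, each space $\Hc_\infty(\lambda)$ of general Dirichlet series is isomorphic to a complemented subspace of the ordinary one.

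\medskip

Behind this lies a result which holds for every $p$: all finite dimensional subspaces of $L_p$ occur in $\Hc_p$ as almost contractively complemented subspaces. Since $\Hc_p$ is itself a subspace of $L_p$, no other finite dimensional space can occur in this way. Further applications concern the dual of $\Hc_1$, the uniform approximation property, and a converse of the theorem on Riesz means.

\medskip

The rest of the introduction fixes notation and recalls earlier work. The results are stated in Section \ref{results} and proved in Section \ref{proofs}.

\subsection{Hardy spaces on Dirichlet groups}
We follow \cite{DS1}. A frequency is a strictly increasing, unbounded sequence of non-negative reals. A $\lambda$-Dirichlet group is a compact abelian group $G$ with a continuous homomorphism $\beta\colon\R\to G$ of dense range, such that each $e^{-i\lambda_n\cdot}$ equals $h_{\lambda_n}\circ\beta$ for some character $h_{\lambda_n}$ of $G$. The space $H_p^\lambda(G)$ consists of the $f\in L_p(G)$ whose Fourier transform is carried by these characters. The series $\sum\widehat f(h_{\lambda_n})e^{-\lambda_ns}$, normed by $\|f\|_p$, form $\Hc_p(\lambda)$, and this space does not depend on $G$. We write $\Ac(\lambda)$ for the closure of the $\lambda$-Dirichlet polynomials in $\Hc_\infty(\lambda)$.

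\medskip

One may take for $G$ the dual of the countable group generated by $\lambda$, which is metrizable. Since $H^\lambda_\infty(G)$ is weak$^*$ closed in $L_\infty(G)$, it follows that $\Hc_\infty(\lambda)$ is always the dual of a separable Banach space.

\medskip

For $\lambda=(\log n)$ we omit $\lambda$ from the notation. Let $\mathfrak p$ be the sequence of primes. The identification of $n^{-s}$ with $z^\alpha$ for $n=\mathfrak p^\alpha$ gives
\[
\Hc_p=H_p(\T^\infty)
\]
isometrically. Moreover, $\Hc_\infty$ is the space of ordinary Dirichlet series which converge to a bounded function on $[\re>0]$, and it equals $H_\infty(B_{c_0})$. See \cite{HLS,Bayart,DGMS}.

\subsection{Riesz means and approximation properties}\label{approx}
A Banach space has the \emph{approximation property} if its identity can be approximated by finite rank operators, uniformly on each compact set. It has the \emph{bounded approximation property} if this can be done with operators of uniformly bounded norm. It has the \emph{uniform approximation property} if there are a constant $c$ and a function $r$ such that every $d$-dimensional subspace is fixed pointwise by an operator of norm at most $c$ and rank at most $r(d)$.

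\medskip

By \cite[Lemma 3.10]{DS2}, for fixed $k>0$ the Riesz means
\[
R^{\lambda,k}_x\Big(\sum a_ne^{-\lambda_ns}\Big)=\sum_{\lambda_n<x}a_n\Big(1-\frac{\lambda_n}{x}\Big)^ke^{-\lambda_ns},\qquad x>0,
\]
are convolutions with measures of uniformly bounded norm. Thus $\Ac(\lambda)$ and the spaces $\Hc_p(\lambda)$, $p<\infty$, have the bounded approximation property.

\medskip

We use the following classical facts. The approximation property passes to complemented subspaces, and from $Y^*$ to $Y$ (see \cite[Section 1.e]{LT}). There are separable Banach spaces without it \cite{Enflo}. In fact $\ell_p$ has a closed subspace without it whenever $1\le p<\infty$ and $p\ne2$; see \cite{Davie} for $p>2$ and \cite{Sz1} for $p<2$.

\subsection{Complemented subspaces}
Scalars are complex unless stated otherwise. For Banach spaces $E$ and $X$ put
\[
\gamma(E,X):=\inf\big\{\|P\|\|J\| \;\big|\; J\colon E\to X,\ P\colon X\to E,\ PJ=\id_E\big\}.
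\]
This is finite if and only if $E$ is isomorphic to a complemented subspace of $X$. It equals $1$ if and only if, for each $\varepsilon>0$, the space $E$ is $(1+\varepsilon)$-isomorphic to a $(1+\varepsilon)$-complemented subspace of $X$. Clearly
\begin{gather*}
\gamma(E,Z)\le\gamma(E,X)\gamma(X,Z),\qquad \gamma(E^*,X^*)\le\gamma(E,X),\\
\gamma\Big(\big(\textstyle\sum E_n\big)_{\ell_p},\ell_p(X)\Big)\le\sup_n\gamma(E_n,X).
\end{gather*}
If only $\|PJ-\id_E\|\le\delta<1$ is known, then $\gamma(E,X)\le\|P\|\|J\|/(1-\delta)$.

\medskip

The next observation is due to Johnson \cite{Johnson}.

\begin{Lemm}\label{johnson}
Let $Y_1\subset Y_2\subset\cdots$ be finite dimensional subspaces of a Banach space $Y$ with dense union. Then $\gamma\big(Y^*,(\sum Y_n^*)_{\ell_\infty}\big)=1$.
\end{Lemm}

\begin{proof}
Let $Jy^*=(y^*|_{Y_n})_n$. For a free ultrafilter $\mathcal U$, define $P((y_n^*))(y)=\lim_{\mathcal U}y_n^*(y)$ on $\bigcup Y_n$, and extend by continuity.
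\end{proof}

We also need Pe\l czy\'nski's decomposition method in the following standard form (see \cite[Section 2.a]{LT}).

\begin{Lemm}\label{decomp}
Assume that $X$ contains a complemented copy of $\ell_\infty(X)$ or of $c_0(X)$. If $\gamma(X,Z)$ and $\gamma(Z,X)$ are both finite, then $Z$ is isomorphic to $X$.
\end{Lemm}

\subsection{Earlier work}
In one variable, Bourgain and Reinov \cite{BR} proved that $H_\infty(\D)$ has the approximation property up to a logarithmic loss. Jones \cite{Jones} proved that $H_1(\T)$ has the uniform approximation property, so that its dual has the bounded approximation property.

\medskip

Natural spaces without the approximation property include the space of bounded operators on $\ell_2$ \cite{Sz2} and spaces of homogeneous polynomials on $\ell_p$, $p<\infty$ \cite{DM}. Milne \cite{Milne} showed that every Banach space is complemented in some uniform algebra, but that algebra is built from the given space. We are not aware of an earlier result which decides the approximation property of $\Hc_\infty$ or identifies its isomorphic type.

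\medskip

For $p<\infty$, Saksman and Seip ask about bases in $\Hc_p$ and for a description of the dual spaces \cite[Problems 2.5, 2.6 and 2.8]{SS}. Ma, Lu and Zu \cite{MLZ} recently studied local unconditional structure in $\Hc_p$ and constructed a Schauder basis of $\Hc_1$. Contractive projections on Hardy spaces which come from cosets, as in Proposition \ref{cube} below, were investigated by Brevig, Ortega-Cerd\`a and Seip \cite{BOS}.

\section{\bf Results}\label{results}
The results are arranged as follows.

\begin{itemize}
\item Finite dimensional subspaces (Section \ref{finite})
\item Bounded Dirichlet series (Section \ref{bounded})
\item The case $p<\infty$ (Section \ref{pfinite})
\item A converse of the theorem on Riesz means (Section \ref{converse})
\item What remains open (Section \ref{open})
\end{itemize}

\subsection{Finite dimensional subspaces}\label{finite}
Everything in Sections \ref{bounded} and \ref{pfinite} rests on the following theorem.

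\begin{Theo}\label{main}
Let $1\le p\le\infty$, and let $E$ be a finite dimensional subspace of $L_p[0,1]$. Then
\[
\gamma(E,\Hc_p)=1,
\]
and the copies of $E$ may be chosen to consist of Dirichlet polynomials. For $p=\infty$ this applies to every finite dimensional Banach space.
\end{Theo}

The proof has three steps, which we state separately. For a finite set $B\subset\Z^M$ let $L_p^B(\T^M)$ be the span of the monomials $z^\alpha$, $\alpha\in B$, in $L_p(\T^M)$.

\begin{Prop}\label{cube}
For every $B\subset\{0,1\}^M$ and $1\le p\le\infty$, the space $L_p^B(\T^M)$ is isometric to a contractively complemented subspace of $\Hc_p$ which consists of Dirichlet polynomials.
\end{Prop}

Note that $L_p^B(\T^M)$ is in general badly complemented in $L_p(\T^M)$. It is the analyticity in many additional variables which cuts out the set $B$.

\medskip

By a \emph{Boolean group} we mean a group isomorphic to some $\{\pm1\}^k$, $k\in\N$. If $G$ is Boolean and $\Lambda\subset\widehat G$, then $\ell_p^\Lambda(G)$ is the span of $\Lambda$ in $\ell_p(G)$, formed with counting measure.

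\begin{Prop}\label{boolean}
For every Boolean group $G$, every $\Lambda\subset\widehat G$ and $1\le p\le\infty$ we have $\gamma(\ell_p^\Lambda(G),\Hc_p)=1$.
\end{Prop}

The third step converts arbitrary linear constraints into constraints on the spectrum.

\begin{Prop}\label{pairs}
Let $1\le p\le\infty$, $p\neq2$, and let $E\subset\ell_p^N$ be spanned by vectors from $\Q^N$. For every $\varepsilon>0$ there are a Boolean group $G$, a set $\Lambda\subset\widehat G$, and operators $J\colon\ell_p^N\to\ell_p(G)$ and $P\colon\ell_p(G)\to\ell_p^N$ such that
\[
PJ=\id,\qquad \|P\|\|J\|\le1+\varepsilon,\qquad J(E)\subset\ell_p^\Lambda(G),\qquad P(\ell_p^\Lambda(G))\subset E.
\]
\end{Prop}

To pass from finite to infinite dimensional subspaces we use one more fact. For $p=\infty$ it goes back to Wojtaszczyk's proof that $H_\infty(\D)$ is isomorphic to its $\ell_\infty$-sum \cite{Woj}.

\begin{Prop}\label{sums}
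For $1\le p\le\infty$ we have $\gamma(\ell_p(\Hc_p),\Hc_p)=1$.
\end{Prop}

\subsection{Bounded Dirichlet series}\label{bounded}
Fix a sequence $(F_n)$ of finite dimensional Banach spaces such that each finite dimensional Banach space is $2$-isomorphic to infinitely many $F_n$. Johnson's space from \cite{Johnson} is
\[
C_\infty:=\Big(\sum_nF_n\Big)_{\ell_\infty}.
\]

\begin{Theo}\label{infty}
For every separable Banach space $Y$ we have $\gamma(Y^*,\Hc_\infty)=1$. Moreover,
\[
\Hc_\infty\ \text{is isomorphic to}\ C_\infty,
\]
and the dual of a separable Banach space is isomorphic to $\Hc_\infty$ if and only if it contains a complemented copy of $\Hc_\infty$.
\end{Theo}

Thus every separable reflexive space, the measures on $[0,1]$, and the bounded operators on $\ell_2$ all occur as complemented subspaces of $\Hc_\infty$. Two further consequences deserve a separate statement.

\begin{Coro}\label{noAP}
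The space $\Hc_\infty=H_\infty(\T^\infty)=H_\infty(B_{c_0})$ fails the approximation property.
\end{Coro}

In other words, there are a norm compact set of bounded Dirichlet series and an $\varepsilon>0$ such that no bounded finite rank operator reproduces all these series up to $\varepsilon$. So no linear summation method can replace the Riesz means at $p=\infty$, even one which is adapted to the given compact set and is not a coefficient multiplier.

\begin{Coro}\label{general}
For every frequency $\lambda$ we have $\gamma(\Hc_\infty(\lambda),\Hc_\infty)=1$.
\end{Coro}

\subsection{The case $p<\infty$}\label{pfinite}
Fix finite dimensional subspaces $E_n$ of $L_1[0,1]$ such that each finite dimensional subspace of $L_1[0,1]$ is $2$-isomorphic to infinitely many $E_n$. The next result answers the duality problem of \cite{SS} for $p=1$ at the level of Banach space isomorphism. It does not give a description in terms of functions.

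\begin{Theo}\label{dual}
For every closed subspace $Y$ of $L_1[0,1]$ we have $\gamma(Y^*,\Hc_1^*)=1$. Moreover,
\[
\Hc_1^*\ \text{is isomorphic to}\ \Big(\sum_nE_n^*\Big)_{\ell_\infty},
\]
and $\Hc_1^*$ fails the approximation property.
\end{Theo}

So the theorem of Jones has no analogue for ordinary Dirichlet series. A similar break with the one variable theory occurs in the reflexive range, where $H_p(\T)$ is isomorphic to $L_p$ and therefore has the uniform approximation property \cite{PR}.

\begin{Coro}\label{noUAP}
Let $1\le p<\infty$. Then $\Hc_p$ has the uniform approximation property if and only if $p=2$.
\end{Coro}

\subsection{A converse of the theorem on Riesz means}\label{converse}
By Section \ref{approx}, every complemented subspace of $\Ac(\lambda)$ is separable and has the bounded approximation property. It turns out that there is no other restriction.

\medskip

Kadec \cite{Kadec} and Pe\l czy\'nski \cite{Pel1,Pel2} showed that there is a Banach space $U$ with a Schauder basis which contains a complemented copy of every separable Banach space with the bounded approximation property.

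\begin{Theo}\label{BAP}
There is an infinite set $\mathcal N\subset\N$ such that, for the frequency $\lambda=(\log n)_{n\in\mathcal N}$, the space $\Ac(\lambda)$ is isomorphic to $U$. Consequently, for a separable Banach space $X$ the following are equivalent:
\begin{itemize}
\item[(1)] $X$ has the bounded approximation property.
\item[(2)] $X$ is isomorphic to a complemented subspace of $\Ac(\lambda)$ for some frequency $\lambda$.
\end{itemize}
\end{Theo}

\subsection{What remains open}\label{open}
The number of primes used in Theorem \ref{main} grows with $E$. Hence we obtain nothing about the approximation property of $H_\infty(\D^n)$ for a fixed $n$. We do not know whether $\mathcal N=\N$ is possible in Theorem \ref{BAP}, and we do not determine the isomorphic type of $\Hc_p$ for $p<\infty$, $p\ne2$.

\section{\bf Proofs}\label{proofs}
We proceed in this order:
\begin{itemize}
\item Proof of Proposition \ref{cube} (Section \ref{s:cube})
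\item Proof of the Propositions \ref{boolean} and \ref{sums} (Section \ref{s:bumps})
\item Proof of Proposition \ref{pairs} (Section \ref{s:pairs})
\item Proof of Theorem \ref{main} (Section \ref{s:main})
\item Proof of the Theorems \ref{infty} and \ref{dual} and of the corollaries (Section \ref{s:infty})
\item Proof of Theorem \ref{BAP} (Section \ref{s:BAP})
\end{itemize}

\subsection{Proof of Proposition \ref{cube}}\label{s:cube}
We describe $B$ by linear inequalities and introduce one variable for the slack of each inequality. The inequalities are the canonical cuts of integer programming \cite{BJ}. Consider the following affine functions of $\alpha\in\Z^M$:
\[
\alpha_i\quad\text{and}\quad 1-\alpha_i\qquad(1\le i\le M),
\]
and, for each $\eta\in\{0,1\}^M\setminus B$,
\[
\sum_{i:\,\eta_i=0}\alpha_i+\sum_{i:\,\eta_i=1}(1-\alpha_i)-1 .
\]
The first $2M$ functions are all non-negative exactly on $\{0,1\}^M$. On this set the function attached to $\eta$ is the Hamming distance to $\eta$ minus one, so it is negative only at $\eta$.

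Collect all these functions, say $r$ in number, into a map $\alpha\mapsto b+L\alpha$ from $\Z^M$ to $\Z^r$. Then $L$ is an injective homomorphism, and
\begin{equation}\label{slack}
b+L\alpha\in\N_0^r\quad\Longleftrightarrow\quad\alpha\in B.
\end{equation}
The dual homomorphism $L^*\colon\T^r\to\T^M$ is surjective and hence preserves Haar measure. Therefore $Jf(w):=w^bf(L^*w)$ is an isometry from $L_p(\T^M)$ into $L_p(\T^r)$, and it maps $z^\alpha$ to $w^{b+L\alpha}$. By \eqref{slack}, it maps $L_p^B(\T^M)$ into $H_p(\T^r)$.

Integration over $\ker L^*$ with its Haar measure defines a contractive projection
\[
Qg(w):=\int_{\ker L^*}g(wt)\,t^{-b}\,dt
\]
on $L_p(\T^r)$. The annihilator of $\ker L^*$ is $L\Z^M$. So $Q$ keeps the Fourier coefficients on $b+L\Z^M$ and removes all others. By \eqref{slack} again, $Q$ maps $H_p(\T^r)$ onto $J(L_p^B(\T^M))$.

Finally, $H_p(\T^r)$ is contractively complemented in $H_p(\T^\infty)$, by integration in the remaining variables. \qed

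\subsection{Proof of the Propositions \ref{boolean} and \ref{sums}}\label{s:bumps}
Both proofs use a standard fact about almost disjointly supported functions. Let $p'$ be the conjugate exponent of $p$.

\begin{Lemm}\label{bumps}
Let $\Omega,\Omega'$ be probability spaces, $1\le p\le\infty$ and $0<\delta<1/3$. Let $(k_i)$ be a countable family of norm one functions in $L_p(\Omega)$, and let $A_i\subset\Omega$ be pairwise disjoint measurable sets with
\[
\sum_i\|k_i\one_{\Omega\setminus A_i}\|_p\le\delta .
\]
Then there are norm one functions $h_i\in L_{p'}(\Omega)$, supported in $A_i$, with $1-2\delta\le\int k_ih_i\le1$. For any such choice the operators
\[
J((f_i))=\sum_ik_i\otimes f_i,\qquad Pf=\Big(\int_\Omega f(\omega,\cdot)h_i(\omega)\,d\omega\Big)_i
\]
between $\ell_p(L_p(\Omega'))$ and $L_p(\Omega\times\Omega')$ satisfy
\[
\|J\|\le1+\delta,\qquad\|P\|\le1,\qquad\|PJ-\id\|\le3\delta .
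\]
\end{Lemm}

\begin{proof}
The $h_i$ exist because $\|k_i\one_{A_i}\|_p\ge1-\delta$. By the inequalities of Minkowski and H\"older, the $i$th entry of $Pf$ has norm at most $\|f\one_{A_i\times\Omega'}\|_p$. Hence $\|P\|\le1$.

Write $J=J_0+J_1$, where $J_0$ is formed with the functions $k_i\one_{A_i}$. Then $\|J_0\|\le1$ and $\|J_1\|\le\delta$. Moreover, $PJ_0$ is the diagonal operator with entries $\int k_ih_i$. The remaining estimates follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boolean}]
Let $G=\{\pm1\}^k$. For $R\in\N$ let $G$ act on $\T^{kR}$ by $(xz)_{i,t}=x_iz_{i,t}$, where $1\le i\le k$ and $1\le t\le R$. Put
\[
K(z)=c\prod_{i,t}(1+z_{i,t})=c\sum_{\alpha\in\{0,1\}^{kR}}z^\alpha,\qquad K_x(z)=K(xz),
\]
with $c>0$ chosen so that $\|K\|_p=1$. Let
\[
A=\{z\mid |K(z)|>|K(xz)|\text{ for all }x\in G,\ x\ne1\}.
\]
The sets $xA$, $x\in G$, are pairwise disjoint, and outside $A$ we have $|K|\le\sum_{x\neq1}|KK_x|^{1/2}$. Consider the following quotient of norms on $\T$:
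\[
\rho:=\frac{\big\||1+w|^{1/2}|1-w|^{1/2}\big\|_p}{\|1+w\|_p}.
\]
We have $\rho<1$. For $p<\infty$ this is the strict Cauchy--Schwarz inequality, and for $p=\infty$ we have $\rho=2^{-1/2}$. Since the variables separate, $\||KK_x|^{1/2}\|_p\le\rho^R$ for $x\ne1$. Hence
\[
\sum_{x\in G}\|K_x\one_{\T^{kR}\setminus xA}\|_p\le|G|^2\rho^R .
\]

Given $0<\delta<1/3$, choose $R$ so that the right hand side is at most $\delta$. Apply Lemma \ref{bumps} to the functions $K_x$ and the sets $xA$, with $\Omega'$ a point. We may take $h_x(z)=h(xz)$, where $h$ is the function chosen for $x=1$. This gives $J\colon\ell_p(G)\to L_p(\T^{kR})$ and $P\colon L_p(\T^{kR})\to\ell_p(G)$.

Each $\alpha\in\{0,1\}^{kR}$ defines a character $\chi_\alpha$ of $G$ through $(xz)^\alpha=\chi_\alpha(x)z^\alpha$. For $\chi\in\widehat G$ and $\alpha\in\{0,1\}^{kR}$ we compute
\[
J\chi=c\,|G|\sum_{\alpha:\ \chi_\alpha=\chi}z^\alpha,\qquad P(z^\alpha)=\Big(\int z^\alpha h(z)\,dz\Big)\chi_\alpha .
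\]
Put $B=\{\alpha\in\{0,1\}^{kR}\mid\chi_\alpha\in\Lambda\}$. Then $J$ maps $\ell_p^\Lambda(G)$ into $L_p^B(\T^{kR})$, and $P$ maps $L_p^B(\T^{kR})$ into $\ell_p^\Lambda(G)$. Therefore
\[
\gamma\big(\ell_p^\Lambda(G),L_p^B(\T^{kR})\big)\le\frac{1+\delta}{1-3\delta}.
\]
Now apply Proposition \ref{cube} and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sums}]
Identify $\Hc_p$ with $H_p(\T\times\T^\infty)$. Choose pairwise disjoint arcs $A_i\subset\T$, $i\in\N$, with centres $\zeta_i$. Let $k_i$ be the $L_p$-normalization of $(1+\overline{\zeta_i}w)^{R_i}$. If the $R_i$ are large enough, then Lemma \ref{bumps} applies with $\Omega=\T$, $\Omega'=\T^\infty$ and any prescribed $\delta$.

The operator $P$ maps $H_p(\T\times\T^\infty)$ into $\ell_p(H_p(\T^\infty))$. The operator $J$ maps $\ell_p(H_p(\T^\infty))$ into $H_p(\T\times\T^\infty)$. Indeed, the series defining $J$ converges in norm if $p<\infty$, and boundedly almost everywhere if $p=\infty$. Letting $\delta\to0$ gives the claim.
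\end{proof}

\subsection{Proof of Proposition \ref{pairs}}\label{s:pairs}
Let $I$ be a finite set and $n$ a positive multiple of $4$. Consider the Boolean group
\[
\Gamma(I,n)=\Big\{y\in\{\pm1\}^{I\times\{1,\dots,n\}}\ \Big|\ \prod_{t=1}^ny_{a,t}=1\text{ for all }a\in I\Big\},
\]
and let $G(I,n)$ be its dual group. We regard the elements $y\in\Gamma(I,n)$ as the characters of $G(I,n)$.

The coordinate functions $x_{a,t}\colon y\mapsto y_{a,t}$ are pairwise distinct elements of $G(I,n)$. As a Boolean group, $G(I,n)$ is generated by them subject only to the relations $\prod_tx_{a,t}=1$, $a\in I$. So each $x\in G(I,n)$ has the form
\[
x=\prod_{a\in I}\prod_{t\in S_a}x_{a,t},
\]
where each set $S_a$ is determined up to complementation. We choose $|S_a|\le n/2$ and write $j_a(x)=|S_a|$ and $|x|=\sum_aj_a(x)$.

We call $X_a=\{x_{a,1},\dots,x_{a,n}\}$ the $a$th \emph{row}. The union of the rows is $\{x\mid|x|=1\}$. For a function $f$ on $G(I,n)$ let $M_nf\in\C^I$ be its vector of row means,
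\[
M_nf(a)=\frac1n\sum_{x\in X_a}f(x).
\]
In particular, $M_ny(a)=\frac1n\sum_ty_{a,t}$ for a character $y$.

The following lemma is the key construction. It gives a function which is essentially supported on the rows and has prescribed values there, and whose spectrum only contains characters with row means proportional to these values.

\begin{Lemm}\label{slices}
Let $e\in(4\Z)^I$ and $2<p\le\infty$. For all large multiples $n$ of $4$ there is a function $u_n$ on $G(I,n)$ such that:
\begin{itemize}
\item[(1)] $u_n$ is a linear combination of characters $y$ with $M_ny=\pm e/n$.
\item[(2)] $u_n=e(a)$ on $X_a$ for every $a\in I$.
\item[(3)] $\|u_n\one_{\{|x|\ne1\}}\|_p=o(n^{1/p})$ as $n\to\infty$.
\end{itemize}
\end{Lemm}

\begin{proof}
All implied constants may depend on $I$, $e$, $p$ and the fixed integers $m$, $j$, $j_0$ below, but not on $n$.

For $m\in4\Z$ and $n\ge|m|$ let $\Sigma_m$ be the set of all $y\in\{\pm1\}^n$ with $\sum_ty_t=m$. Let $\kappa_j(m)$ be the mean of $y_1\cdots y_j$ over $\Sigma_m$. These are normalized Krawtchouk polynomials. Clearly
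\[
|\kappa_j(m)|\le1,\qquad\kappa_0(m)=1,\qquad\kappa_1(m)=\frac mn,\qquad\kappa_j(-m)=(-1)^j\kappa_j(m).
\]
Multiplying $y_1\cdots y_j$ by $\sum_ty_t$ and averaging gives
\[
m\,\kappa_j(m)=j\,\kappa_{j-1}(m)+(n-j)\,\kappa_{j+1}(m),\qquad1\le j<n.
\]
By induction on $j$ it follows that, for fixed $j$ and $m$,
\begin{equation}\label{low}
\kappa_j(m)=O\big(n^{-\lceil j/2\rceil}\big).
\end{equation}
Parseval's identity on $\{\pm1\}^n$ and Stirling's formula give
\begin{equation}\label{parseval}
\sum_{j=0}^n\binom nj\kappa_j(m)^2=\frac{2^n}{|\Sigma_m|}=O(n^{1/2}).
\end{equation}
Consequently, for fixed $j_0$ and $m$,
\begin{equation}\label{high}
\max_{j_0\le j\le n/2}|\kappa_j(m)|=O\Big(n^{1/4}\binom n{j_0}^{-1/2}\Big)=O\big(n^{1/4-j_0/2}\big).
\end{equation}

Each element of $\Sigma_m$ has $(n-m)/2$ negative entries, and this number is even. Hence $\prod_{a\in I}\Sigma_{e(a)}$ is a subset of $\Gamma(I,n)$. Let $v_e$ be the mean of the characters in this subset, so that
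\[
v_e(x)=\prod_{a\in I}\kappa_{j_a(x)}(e(a)).
\]
Define
\[
u_n=\frac n2\,(v_e-v_{-e}).
\]
Then (1) holds. Since $v_{-e}(x)=(-1)^{|x|}v_e(x)$, we have $u_n(x)=nv_e(x)$ if $|x|$ is odd, and $u_n(x)=0$ otherwise. For $x\in X_a$ this gives $u_n(x)=n\kappa_1(e(a))=e(a)$, which is (2).

To prove (3), first fix an odd number $j\ge3$. There are $O(n^j)$ points with $|x|=j$. At each of them $u_n(x)=O(n^{1-(j+1)/2})$ by \eqref{low}. Since $p>2$,
\begin{equation}\label{level}
\|u_n\one_{\{|x|=j\}}\|_p=O\big(n^{j/p-(j-1)/2}\big)=n^{1/p}\,O\big(n^{(j-1)(1/p-1/2)}\big)=o(n^{1/p}).
\end{equation}
Next fix $j_0$, and let $T=\{x\mid|x|>|I|j_0\}$. Every $x\in T$ has $j_a(x)>j_0$ for some $a$. So $\|v_e\one_T\|_\infty=O(n^{1/4-j_0/2})$ by \eqref{high}. Moreover, $\|v_e\|_2=O(n^{|I|/4})$ by \eqref{parseval}. Therefore
\[
\|u_n\one_T\|_p\le n\,\|v_e\|_2^{2/p}\,\|v_e\one_T\|_\infty^{1-2/p}
=O\Big(n^{1+\frac{|I|}{2p}+(\frac14-\frac{j_0}2)(1-\frac2p)}\Big).
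\]
We choose $j_0$ so large that this exponent is negative. The finitely many odd levels $3\le j\le|I|j_0$ are covered by \eqref{level}, and (3) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pairs}]
Assume first that $p>2$. Let $I=\{1,\dots,N\}$, $G=G(I,n)$, $P=M_n$ and
\[
\Lambda=\{y\in\widehat G\mid M_ny\in E\}.
\]
Then $P(\ell_p^\Lambda(G))\subset E$ by definition, and $\|P\|\le n^{-1/p}$. The operator $J_0e=\sum_ae(a)\one_{X_a}$ satisfies $PJ_0=\id$ and $\|J_0\|=n^{1/p}$.

Fix a basis $e_1,\dots,e_N$ of $\C^N$ such that $e_1,\dots,e_d$ belong to $(4\Z)^N$ and span $E$. For $i\le d$ let $Je_i$ be the function given by Lemma \ref{slices} for $e=e_i$. For $i>d$ put $Je_i=J_0e_i$.

By (1) we have $J(E)\subset\ell_p^\Lambda(G)$. By (2) the functions $Je_i$ and $J_0e_i$ agree on the rows, so $PJ=\id$. By (3), and because the basis does not depend on $n$, we have $\|J-J_0\|=o(n^{1/p})$. Thus $\|P\|\|J\|\le1+o(1)$, and it suffices to take $n$ large.

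\medskip

Now let $1\le p<2$. We use the standard bilinear pairings on $\C^N$ and on the functions on $G$. The annihilator $E^\perp\subset\ell_{p'}^N$ is spanned by rational vectors. Apply the first case to it, and call the resulting objects $G$, $\Lambda_1$, $J_1$, $P_1$. Put
\[
\Lambda=\widehat G\setminus\Lambda_1,\qquad J=P_1^*,\qquad P=J_1^*.
\]
Then $PJ=\id$ and $\|P\|\|J\|\le1+\varepsilon$. The characters of $G$ are real and orthogonal, so $\ell_p^\Lambda(G)$ is the annihilator of $\ell_{p'}^{\Lambda_1}(G)$. Hence $P_1(\ell_{p'}^{\Lambda_1}(G))\subset E^\perp$ implies $J(E)\subset\ell_p^\Lambda(G)$. In the same way, $J_1(E^\perp)\subset\ell_{p'}^{\Lambda_1}(G)$ implies $P(\ell_p^\Lambda(G))\subset E$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s:main}
The case $p=2$ is trivial, so let $p\ne2$.

For every $\varepsilon>0$, the space $E$ is $(1+\varepsilon)$-isomorphic to a subspace of some $\ell_p^N$ which is spanned by vectors from $(\Q+i\Q)^N$. For $p<\infty$, approximate a basis of $E$ by dyadic step functions with such values. For $p=\infty$ and an arbitrary finite dimensional $E$, embed $E$ by means of a finite net in the dual sphere, and then perturb a basis. So we may assume that $E$ itself is a subspace of this kind.

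Let $F\subset\ell_p^{2N}$ be the complex span of the real vectors $(\re e,\im e)$, $e\in E$. It is spanned by vectors from $\Q^{2N}$. Define
\[
Je=(e,-ie),\qquad P(f,g)=\tfrac12(f+ig).
\]
Since $Je=(\re e,\im e)-i\,(\re(ie),\im(ie))$, the operator $J$ maps $E$ into $F$. Since $P(\re e,\im e)=e/2$, the operator $P$ maps $F$ into $E$. Moreover $PJ=\id$, $\|J\|=2^{1/p}$ and $\|P\|\le2^{-1/p}$. Thus $\gamma(E,F)=1$.

By Proposition \ref{pairs}, for each $\varepsilon>0$ there are $G$ and $\Lambda$ with $\gamma(F,\ell_p^\Lambda(G))\le1+\varepsilon$. Together with Proposition \ref{boolean} this gives $\gamma(E,\Hc_p)\le1+\varepsilon$. The last embedding in this chain is that of Proposition \ref{cube}, so the copy of $E$ consists of Dirichlet polynomials. \qed

\subsection{Proof of the Theorems \ref{infty} and \ref{dual} and of the corollaries}\label{s:infty}
Theorem \ref{main} and Proposition \ref{sums} show that
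\begin{equation}\label{allsums}
\gamma\Big(\big(\textstyle\sum Z_n\big)_{\ell_p},\Hc_p\Big)=1
\end{equation}
for every sequence of finite dimensional subspaces $Z_n$ of $L_p[0,1]$. For $p=\infty$ the $Z_n$ may be arbitrary finite dimensional spaces.

\begin{proof}[Proof of Theorem \ref{infty}]
Let $Y$ be separable, and choose $(Y_n)$ as in Lemma \ref{johnson}. That lemma and \eqref{allsums}, applied with $Z_n=Y_n^*$, give $\gamma(Y^*,\Hc_\infty)=1$.

Now let $Z$ be the dual of a separable space with $\gamma(\Hc_\infty,Z)<\infty$. We have just seen that $\gamma(Z,\Hc_\infty)<\infty$. By Proposition \ref{sums} and Lemma \ref{decomp}, $Z$ is isomorphic to $\Hc_\infty$. The converse implication is trivial.

It remains to apply this to $Z=C_\infty$, which is the dual of the separable space $(\sum F_n^*)_{\ell_1}$. Write $\Hc_\infty=Y^*$ with $Y$ separable. The spaces $Y_n^*$ are $2$-isomorphic to members of $(F_m)$ with pairwise distinct indices. So $(\sum Y_n^*)_{\ell_\infty}$ is isomorphic to a complemented subspace of $C_\infty$, and Lemma \ref{johnson} yields $\gamma(\Hc_\infty,C_\infty)<\infty$.
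\end{proof}

\begin{proof}[Proof of the Corollaries \ref{noAP} and \ref{general}]
Let $Y$ be a separable space without the approximation property. Then $Y^*$ fails it too, and $Y^*$ is isomorphic to a complemented subspace of $\Hc_\infty$. This proves Corollary \ref{noAP}. Corollary \ref{general} holds because $\Hc_\infty(\lambda)$ is the dual of a separable space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dual}]
Dualizing \eqref{allsums} and Proposition \ref{sums} for $p=1$ gives
\begin{equation}\label{dualsums}
\gamma\Big(\big(\textstyle\sum Z_n^*\big)_{\ell_\infty},\Hc_1^*\Big)=1,\qquad\gamma\big(\ell_\infty(\Hc_1^*),\Hc_1^*\big)=1
\end{equation}
for all finite dimensional subspaces $Z_n$ of $L_1[0,1]$. With Lemma \ref{johnson} we obtain $\gamma(Y^*,\Hc_1^*)=1$ for every closed subspace $Y$ of $L_1[0,1]$. Taking for $Y$ a subspace of $\ell_1$ without the approximation property, we see that $\Hc_1^*$ fails this property.

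The space $\Hc_1$ is a subspace of $L_1(\T^\infty)$, which is isometric to $L_1[0,1]$. So Lemma \ref{johnson} and the choice of $(E_n)$ show that $\Hc_1^*$ is isomorphic to a complemented subspace of $(\sum E_n^*)_{\ell_\infty}$. The asserted isomorphism now follows from \eqref{dualsums} and Lemma \ref{decomp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noUAP}]
Hilbert spaces have the uniform approximation property. Let $p\ne2$, and assume that $\Hc_p$ has it, with constant $c$ and function $r$. We show that every closed subspace $Y$ of $\ell_p$ then has the bounded approximation property, contrary to Section \ref{approx}.

Let $F\subset Y$ have dimension $d$. Choose finite dimensional spaces $F\subset Y_1\subset Y_2\subset\cdots$ with dense union in $Y$. By Theorem \ref{main} there are $J_n\colon Y_n\to\Hc_p$ and $P_n\colon\Hc_p\to Y_n$ with $P_nJ_n=\id$ and $\|P_n\|\|J_n\|\le2$. Let $S_n$ be an operator on $\Hc_p$ of norm at most $c$ and rank at most $r(d)$ which fixes $J_n(F)$ pointwise.

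The operators $T_n=P_nS_nJ_n$ on $Y_n$ fix $F$ pointwise and have norm at most $2c$. Their pointwise weak$^*$ limit along a free ultrafilter extends to an operator $T\colon Y\to Y^{**}$ with the same two properties. Its rank is at most $r(d)$, because the vanishing of the determinants $\det(y_i^*(T_ny_j))_{i,j\le r(d)+1}$ passes to the limit.

By the principle of local reflexivity there is an operator $V\colon T(Y)\to Y$ of norm at most $2$ which is the identity on $T(Y)\cap Y$. Then $VT$ is a finite rank operator on $Y$ of norm at most $4c$ which fixes $F$ pointwise.
\end{proof}

\subsection{Proof of Theorem \ref{BAP}}\label{s:BAP}
We iterate Lemma \ref{slices} along a basis of $U$. This embeds $U$ complementably into a translation invariant space on the Cantor group, which we then transfer to $\T^\infty$.

\medskip

\emph{Step 1: a model for $U$.} Every complex Banach space is complemented in the complexification of its underlying real space, by the maps $x\mapsto x\otimes1-(ix)\otimes i$ and $x\otimes\zeta\mapsto\zeta x/2$. So we may take for $U$ the complexification of the real universal space.

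Embed the real space isometrically into the real continuous functions on the Cantor set $\Delta$. By the principle of small perturbations, we may replace its basis by an equivalent basic sequence of locally constant functions with rational values, and we may then rescale these functions. Thus we assume that $U$ is a closed subspace of $C(\Delta)$ with a basis $(e_j)$ of locally constant functions with values in $4\Z$. Let $b$ be the basis constant and $e_j^*$ the coefficient functionals.

Choose finite partitions $I_1,I_2,\dots$ of $\Delta$ into non-empty clopen sets, each refining the previous one, such that $e_j$ is constant on the cells of $I_j$. We regard $e_j$ also as an element of $(4\Z)^{I_j}$.

\medskip

\emph{Step 2: the group.} Put $n_0=1$. Choose $n_j$ inductively as a multiple of $4n_{j-1}$ which is so large that Lemma \ref{slices}, with $p=\infty$ and $e=e_j$, gives a function $u_j$ on $G_j:=G(I_j,n_j)$ satisfying
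\begin{equation}\label{offrows}
|u_j(x)|\le2^{-j}/\|e_j^*\|\qquad\text{whenever }|x|\ne1 .
\end{equation}
For $j\ge2$ and $a\in I_j$ let $a'\in I_{j-1}$ be the cell containing $a$. Define $\theta_j\colon G_j\to G_{j-1}$ on the generators by
\[
\theta_j(x_{a,t})=x_{a',t'},\qquad t'\equiv t\pmod{n_{j-1}} .
\]
This maps the row $X_a$ onto the row $X_{a'}$ with constant multiplicity $n_j/n_{j-1}$. So it respects the defining relations and extends to a surjective homomorphism.

Let $G$ be the projective limit of the groups $G_j$. Its dual is a countably infinite vector space over the field with two elements, so $G$ is isomorphic to $\{\pm1\}^\N$. We regard functions on $G_j$ as functions on $G$.

\medskip

\emph{Step 3: the operators.} For a function $f$ on $G_j$ put
\[
Pf=\sum_{a\in I_j}M_{n_j}f(a)\,\one_a\in C(\Delta).
\]
Because the multiplicities are constant, this does not depend on the level $j$ at which $f$ is considered. Hence $P$ extends to a contraction from $C(G)$ to $C(\Delta)$.

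Let $\Lambda=\{\chi\in\widehat G\mid P\chi\in U\}$, and let $C^\Lambda(G)$ be the closed span of $\Lambda$ in $C(G)$. Then $P(C^\Lambda(G))\subset U$. By Lemma \ref{slices}, $u_j\in C^\Lambda(G)$ and $Pu_j=e_j$.

For a finite sum $f=\sum_{j\le r}c_je_j$ define $Jf=\sum_{j\le r}c_ju_j$. Fix $g=(g_j)\in G$. If $g_j\in X_a$ and $j\geq2$, then $g_{j-1}\in X_{a'}$. Hence the indices $j\le r$ for which $g_j$ lies in a row form an initial segment $\{1,\dots,s\}$, possibly empty, and the corresponding cells are nested. Let $\omega\in\Delta$ be a point which belongs to all of these cells. By Lemma \ref{slices} (2) and \eqref{offrows},
\[
|Jf(g)|\le\Big|\sum_{j\le s}c_je_j(\omega)\Big|+\sum_{s<j\le r}\frac{2^{-j}|c_j|}{\|e_j^*\|}\le(b+1)\|f\|.
\]
So $J$ extends to $U$, and $PJ=\id_U$. This proves $\gamma(U,C^\Lambda(G))\le b+1$.

\medskip

\emph{Step 4: transfer to Dirichlet series.} Identify $G$ with $\{\pm1\}^\N$. Identify $\Lambda$ with a family of finite sets $S\subset\N$, where $S$ stands for the character $\prod_{k\in S}x_k$. Let $\mathcal N$ be the set of all $n=\mathfrak p^\alpha$ such that $\{k\mid\alpha_k\text{ odd}\}\in\Lambda$. This set is infinite. For $\lambda=(\log n)_{n\in\mathcal N}$, the space $\Ac(\lambda)$ is the closed span in $C(\T^\infty)$ of the monomials $z^\alpha$ with $\mathfrak p^\alpha\in\mathcal N$. Restriction to $\{\pm1\}^\N$ is therefore a contraction from $\Ac(\lambda)$ to $C^\Lambda(G)$.

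We construct a right inverse with the classical device of a conformal map onto a thin ellipse. Let $\varphi_k$ be the conformal map of $\D$ onto
\[
\{\zeta\in\C\mid|1+\zeta|+|1-\zeta|<2(1+2^{-k})\}
\]
with $\varphi_k(0)=0$ and $\varphi_k'(0)>0$. It is odd. Put $t_k=\varphi_k^{-1}(1)$ and $r_k(w)=\varphi_k(t_kw)$. Then $r_k$ is odd and holomorphic near $\overline\D$, and $r_k(\pm1)=\pm1$.

For a function $f$ on $G$ which depends only on the first $m$ coordinates, put
\[
Wf(z)=\sum_{x\in\{\pm1\}^m}f(x)\prod_{k=1}^m\frac{1+x_kr_k(z_k)}2 .
\]
This does not depend on $m$, and
\[
\|Wf\|_\infty\le\prod_{k}(1+2^{-k})\,\|f\|_\infty\le3\|f\|_\infty .
\]
The restriction of $Wf$ to $\{\pm1\}^\N$ is $f$. Finally, $W$ maps $\prod_{k\in S}x_k$ to $\prod_{k\in S}r_k(z_k)$, and all monomials of this function have odd exponents exactly on $S$. Hence $W$ extends to an operator from $C^\Lambda(G)$ to $\Ac(\lambda)$, and $\gamma(C^\Lambda(G),\Ac(\lambda))\le3$.

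\medskip

\emph{Step 5: conclusion.} Steps 3 and 4 give $\gamma(U,\Ac(\lambda))<\infty$. The space $\Ac(\lambda)$ is separable and, by the theorem on Riesz means from Section \ref{approx}, has the bounded approximation property. The space $c_0(U)$ also has these two properties. So both are isomorphic to complemented subspaces of $U$, and Lemma \ref{decomp} shows that $\Ac(\lambda)$ is isomorphic to $U$.

The implication (1)$\Rightarrow$(2) now follows from the universality of $U$, and (2)$\Rightarrow$(1) follows from Section \ref{approx}. \qed

\end{document}
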